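# The algebraic subgroup theorem in arbitrary transcendence degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a finitely generated group of complex or $p$-adic points of a semiabelian variety over a number field. Suppose that $\Gamma$ lies in an $n$-dimensional analytic subgroup and is defined over a field of transcendence degree $t$. We prove an algebraic subgroup theorem for $\Gamma$ that holds for all $n$ and $t$, with no Diophantine ("technical") hypothesis. In particular, for a Weierstrass function with algebraic invariants and linearly independent $\theta_1,\dots,\theta_m$ and $\kappa_1,\dots,\kappa_\ell$, the numbers $\wp(\theta_i\kappa_j)$ generate a field of transcendence degree at least $\frac{m\ell}{2m+\ell}-1$.

**Contents.** 1 Introduction. 2 Approximating varieties. 3 Special subvarieties. 4 Proof of the main theorems. A Proof of Proposition 2.3.

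## 1 Introduction

Let $K$ be $\mathbb C$ or a finite extension of $\mathbb Q_p$, and $G$ a semiabelian variety of dimension $d$ over a number field $k\subset K$. In the $p$-adic case, the exponential map of $G$ is taken on a small ball where it inverts the logarithm. Put $\rho=1$ if $G$ is a torus, and $\rho=2$ otherwise. For a finite set of numbers or points, $T(\cdot)$ denotes the transcendence degree of the field they generate.

**1.1 Theorem I.** *Let $y_1,\dots,y_\ell\in\operatorname{Lie}G(K)$ span a $K$-vector space $V$ of dimension $n\ge1$. Let $\Gamma$ be the group generated by the points $\gamma_j=\exp y_j$, and $t=T(\gamma_1,\dots,\gamma_\ell)$. For all $a,b>0$ with $a+\rho b=1$, there is a connected algebraic subgroup $H\subset G_{\bar{\mathbb Q}}$ with*
$$a\dim H+b\operatorname{rank}(\Gamma/\Gamma\cap H)\le(t+1)n.$$

**1.2 Theorem II.**

1. *Let $E$ be $\mathbb G_m$ ($\rho=1$) or an elliptic curve over $k$ ($\rho=2$). Let $\theta_1,\dots,\theta_m\in K$ be linearly independent over $F=\operatorname{End}(E_{\bar{\mathbb Q}})\otimes\mathbb Q$, and $\kappa_1,\dots,\kappa_\ell\in K$ linearly independent over $\mathbb Q$, with all $\theta_i\kappa_j$ in the domain of $\exp_E$. Then*
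$$T(\{\exp_E(\theta_i\kappa_j)\})\ge\frac{m\ell}{\rho m+\ell}-1.$$
2. *If in Theorem I the group $G$ is a geometrically simple abelian variety and $\Gamma$ has rank $\ell$, then $(t+1)n\ge\frac{d\ell}{2d+\ell}$.*

**1.3 Corollary.**

1. *If $\wp$ has algebraic invariants and $\zeta\in\mathbb C$ is transcendental, then, omitting poles, $T(\wp(\zeta),\dots,\wp(\zeta^N))\ge N/6-1$.*
2. *Let $A/\bar{\mathbb Q}$ be a simple abelian variety of dimension $d$, let $V\subset\operatorname{Lie}A(\mathbb C)$ be a subspace of dimension $n$, and let $L\subset\mathbb C$ be algebraically closed of transcendence degree $t$. If $(t+1)n<d$, then $\exp V\cap A(L)$ has finite rank, at most $\frac{2d(t+1)n}{d-(t+1)n}$.*
3. *Let $A/\mathbb Q$ be geometrically simple of dimension $d$, and $\Gamma\subset A(\mathbb Q_p)$ finitely generated of rank $\ell$ and defined over a field of transcendence degree $t$. Then the $p$-adic closure of $\Gamma$ has dimension at least $\frac{d\ell}{(t+1)(2d+\ell)}$.*

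PROOF. For part 1, take $m=\ell=\lceil N/2\rceil$, $\theta_i=\zeta^i$ and $\kappa_j=\zeta^{j-1}$ in Theorem II.1. Parts 2 and 3 solve the inequality of Theorem II.2 for $\ell$ and for $n$. In part 3, the dimension of the closure is that of the span of the logarithms. ∎

For $t\le1$, results of this kind are classical ([LN], ch. 13). For larger $t$, the theorems of Masser–Wüstholz [MW], Philippon [Ph1], Waldschmidt [Wa2] and Diaz [Di] assume a measure of linear independence. Removing this hypothesis is an old problem; see [LN], ch. 14, and [BHKS], §2.3. For the numbers $e^{\theta_i\kappa_j}$ with real $\theta_i,\kappa_j$, Massold [Ma] gives a bound of order $\sqrt{\min(m,\ell)}$, and derives the bound of Theorem II.1 from a conjecture of Zilber–Pink type. The idea of treating a failure of the hypothesis as an unlikely intersection is taken from his paper.

In December 2026, OpenAI announced proofs of Schanuel's conjecture, of its $p$-adic analogue, and of results on periods [OA]. I know these only through citations and do not use them. They would supersede the toric case of Theorem I, so its main interest lies in the other semiabelian varieties, for which I know of no comparable unconditional statement. Theorem I does not give the strict inequality that Diaz obtains under the technical hypothesis, nor does it treat groups with transcendental moduli.

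The proof specializes $(\gamma_1,\dots,\gamma_\ell)$ to a nearby variety $Z$ that satisfies a Liouville inequality. New relations among the points may hold on $Z$, and they weaken the auxiliary polynomial. They also confine $Z$ to a smaller variety, which strengthens the Liouville inequality. Proposition 3.4 shows that the gain always makes up for the loss.

The following notation is used throughout. Let $\mathbb C_v$ be $\mathbb C$ or $\mathbb C_p$. Embed $G$ in a projective space, by $\mathbb G_m^d\subset\mathbb P^d$ for a torus and as in Serre's appendix to [Wa1] otherwise. Embed $G^\ell$ by the Segre map. Let $\Theta=(\gamma_1,\dots,\gamma_\ell)$, and let $X$ be its projective Zariski closure over $\bar{\mathbb Q}$, so that $\dim X=t$.

Enlarge $k$ and $K$ so that $X$, the characters of the toric part $G_0$, and the endomorphisms of $G/G_0$ are defined over $k$. A connected algebraic subgroup of a power of $G$ is determined by its maximal torus and its image in the abelian quotient, so it is then defined over $k$. Constants $c$ and implied constants are independent of the large parameter $\Delta$ and of all objects that vary with it.

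Forms have positive degree. The *size* of a form $Q$ is $\deg Q+h(Q)$. With maximum norms, put $\|Q\|=|Q(\Theta)|/(|Q|\,|\Theta|^{\deg Q})$. For a $k$-irreducible projective variety $Z$, put $\tau(Z)=\deg Z+h(Z)$, where $h(Z)$ is the height of the Chow form. Let $\operatorname{dist}Z$ be the projective distance from $\Theta$ to $Z(\mathbb C_v)$, and $|Z|$ Nesterenko's absolute value at $\Theta$ of the ideal of $Z$.

**1.4 Proposition.** *There is $c\ge1$ such that the following holds for every such $Z$, with $e=\dim Z$.*

1. *$\log|Z|\le\log\operatorname{dist}Z+c\tau(Z)$, and $\deg Z\cdot\log\operatorname{dist}Z\le\frac1{e+1}\log|Z|+c\tau(Z)$.*
2. *Let $Q$ be a form over $k$ of size at most $\Delta$ that does not vanish on $Z$. Put $\delta=|Z|$ if $\|Q\|\le\operatorname{dist}Z$, and $\delta=\|Q\|$ otherwise. The components $Z_\nu$ of $Z\cap\{Q=0\}$ carry multiplicities $m_\nu\ge1$ with*
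$$\sum m_\nu\tau(Z_\nu)\le c\Delta\tau(Z),\qquad\sum m_\nu\log|Z_\nu|\le\log\delta+c\Delta\tau(Z).$$
*For $e=0$ the sums are empty.*

PROOF. [LN], ch. 3, statements 4.7–4.13. ∎

## 2 Approximating varieties

Put $\sigma(Z)=\tau(Z)\Delta^{\dim Z+1}$. The next result replaces Philippon's criterion. The descent follows [Ph1] and [Ph3], but starts from an extremal variety. As a result, every variety containing $Z$ yields a Liouville inequality for $Z$.

**2.1 Proposition.** *There is a constant $M$ such that for every $\Delta\ge1$ there is a $k$-irreducible $Z\subset X$ with $\operatorname{dist}Z\le e^{-\Delta}$ and the following property. If a form $Q$ over $k$ has size at most $\Delta$ and does not vanish on $Z$, then*
$$\|Q\|>\operatorname{dist}Z\qquad\text{and}\qquad\log\|Q\|>-M\sigma(W)$$
*for every $k$-irreducible $W$ with $Z\subset W\subset X$.*

PROOF. With $c$ from 1.4, put $M_i=M/(2(2c)^i)$, and choose $M$ so that $M_t\ge2c(t+1)$. Among the $k$-irreducible $W\subset X$ with $\log\operatorname{dist}W\le-M\sigma(W)$, let $W_0$ minimize $\sigma$. It exists because $X$ qualifies and only finitely many $W$ have bounded $\sigma$.

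Call a $k$-irreducible $Z\subset W_0$ of codimension $i$ in $W_0$ *admissible* if
$$\sigma(Z)\le c^i\sigma(W_0)\qquad\text{and}\qquad\log|Z|\le-M_i\sigma(Z).$$
By 1.4.1, $W_0$ is admissible, and every admissible $Z$ has $\operatorname{dist}Z\le e^{-\Delta}$. Take an admissible $Z$ of least dimension.

Suppose that $\|Q\|\le\max(\operatorname{dist}Z,e^{-M\sigma(W_0)})$. In either case of 1.4.2 we then have $\log\delta\le-M_i\sigma(Z)$. Hence
$$\sum m_\nu\sigma(Z_\nu)\le c\sigma(Z),\qquad\sum m_\nu\log|Z_\nu|\le-\tfrac12M_i\sigma(Z).$$
This is absurd if $\dim Z=0$, and otherwise it makes some $Z_\nu$ admissible. So $\|Q\|$ exceeds that maximum.

This proves the first inequality, and the second when $\sigma(W)\ge\sigma(W_0)$. If $\sigma(W)<\sigma(W_0)$, minimality gives
$$\|Q\|>\operatorname{dist}Z\ge\operatorname{dist}W>e^{-M\sigma(W)}.\qquad∎$$

When subvarieties of $X$ are compared with subgroups, they are tacitly intersected with $G^\ell$. For an algebraic subgroup $J\subset G^\ell$, let $f(J)$ be the dimension of the image of $X$ in $G^\ell/J$.

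**2.2 Lemma.** *There is a nonempty $k$-open $X^\circ\subset X\cap G^\ell$ such that, for every $J$ that meets $X^\circ$:*

1. *every component of $X^\circ\cap J$ has dimension $t-f(J)$;*
2. *if $f(J)=1$, the closure of the image of $X$ in $G^\ell/J$ is a connected algebraic subgroup.*

PROOF. We use the weak Zilber–Pink theorem ([Ki], Theorem 4.6, applied repeatedly; see [BK], §11). It gives a finite set $\mathcal B$ of connected algebraic subgroups with the following property. For every $J$ and every component $W\ni z$ of $X\cap(z+J)$, some $B\in\mathcal B$ satisfies
$$\dim W\le\dim(X\cap(z+B))-\dim B/(B\cap J).$$
Choose $X^\circ$ so that $\dim(X\cap(z+B))=t-f(B)$ for all $z\in X^\circ$ and $B\in\mathcal B$. We always have $\dim W\ge t-f(J)$ and $f(J)\le f(B)+\dim B/(B\cap J)$. So for $z\in X^\circ$ both are equalities. This proves part 1.

Let $f(J)=1$ and $z\in X^\circ\cap J$. If $f(B)=0$, then $X\subset z+B$, and the image of $B$ has dimension one, as required.

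Otherwise $B\subset J$, and the image of $X$ in $G^\ell/B$ has as closure a curve $C$ over $\bar{\mathbb Q}$. Let $G_C$ be the smallest algebraic subgroup containing $C$. By the Zilber–Pink theorem for curves [BKS], applied after a torsion translation, only finitely many points of $C$ lie in subgroups of $G_C$ of codimension at least two. Remove their preimages from $X^\circ$, for each such $B\in\mathcal B$. Then the image of $G_C$ in $G^\ell/J$ has dimension one. It contains the image of $X$, which is irreducible and passes through $0$. ∎

For $s\in\mathbb Z^\ell$ write $s\cdot x=\sum s_jx_j$. A *pair* $(H,R)$ consists of a connected algebraic subgroup $H\subset G$ and a subgroup $R\subset\mathbb Z^\ell$. In Sections 2, 3 and the appendix, $a,b>0$ are fixed with $a+\rho b<1$. Put
$$J(H,R)=\{x\in G^\ell: s\cdot x\in H\text{ for all }s\in R\},\qquad f(H,R)=f(J(H,R)),$$
$$\varphi(H,R)=a\dim H+b(\ell-\operatorname{rank}R).$$
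Let $\varphi_0$ be the minimum of $\varphi$ over the pairs with $X\subset J(H,R)$. It equals the minimum over $H$ of the left side in Theorem I.

**2.3 Proposition.** *Fix $N\in\mathbb N$ and $\eta>0$. Let $\Delta$ be large, and let $Z\subset X$ be $k$-irreducible and meet $X^\circ$. There are pairs $(H_j,R_j)$, $1\le j\le N$, with $Z\subset J(H_j,R_j)$, $\deg H_j\le\Delta^d$, and $R_j$ generated by vectors of length at most $\Delta$, for which the following holds. Let $\bar\varphi$ and $\bar f$ be the means of the $\varphi(H_j,R_j)$ and of the $f(H_j,R_j)$.*

1. *If $\Delta\le U\le\Delta^{\bar\varphi/n-\eta}$, there is a form $Q$ over $k$ of size at most $\Delta$, not vanishing on $Z$, with $\log\|Q\|\le-U$.*
2. *There is a $k$-irreducible $W$ with $Z\subset W\subset X$ and $\sigma(W)\ll\Delta^{t+1-\bar f+t/N}$.*

The proof is given in the appendix.

## 3 Special subvarieties

Fix an embedding $k\subset\mathbb C$, the given one if $K=\mathbb C$. Let $\Omega$ be the period group of $G$, and $\Omega_0=\Omega\cap\operatorname{Lie}G_0$. Then $\Lambda_G=\Omega\oplus i\Omega_0$ is a full lattice in the real vector space $\operatorname{Lie}G(\mathbb C)$. Let $\pi$ be the projection onto $\mathbb R\Omega$ along $i\mathbb R\Omega_0$. Both $\Lambda_G$ and $\pi$ are functorial in $G$.

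**3.1 Lemma.**

1. *A real subspace that is spanned by vectors of $\Lambda_G$ and stable under $i$ and $\pi$ is the Lie algebra of an algebraic subgroup.*
2. *For connected $H\subset G$, the groups $\Omega\cap\operatorname{Lie}H$ and $\Lambda_H$ have bases of length $\ll(\deg H)^c$. Moreover, $\operatorname{Lie}H$ has a basis over $k$ of height $\ll\log(2\deg H)$.*

PROOF. 1. Such a subspace meets $\operatorname{Lie}G_0$ in the Lie algebra of a subtorus. Modulo this subtorus, its exponential is a compact complex subgroup, which is algebraic by Chow's theorem.

2. Consider the invariant volume of the part of $H$ in a fixed compact neighbourhood of $\exp(\mathbb R\Omega)$. It is $\ll\deg H$ by Wirtinger's theorem, and it is $\gg$ the covolume of $\Omega_H=\Omega\cap\operatorname{Lie}H$. Minkowski's theorem and Cramer's rule give the lattice bases.

Write the elements of $\Omega$ as $\sum\lambda_\nu v_\nu$, with finitely many fixed $k$-linearly independent $\lambda_\nu\in\mathbb C$ and with $v_\nu\in\operatorname{Lie}G(k)$. Since $\operatorname{Lie}H$ is defined over $k$ and spanned over $\mathbb C$ by $\Omega_H$, the components $v_\nu$ of a basis of $\Omega_H$ lie in $\operatorname{Lie}H$ and span it. ∎

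The next lemma is a functional analogue of Theorem I. The rank of an element of $\operatorname{Hom}(R,\operatorname{Lie}G')$ is the dimension of the complex span of its image.

**3.2 Lemma.** *Let $G'$ be a quotient of $G$, and $Y\subset\operatorname{Hom}(R,G')$ a complex algebraic variety of dimension at most $f$. Let $\mathcal Y\subset Y$ be an irreducible analytic germ at $0$, of positive dimension, on which the logarithm has rank at most $n$. Then there are a connected algebraic subgroup $H_1\subset G'$ and a subgroup $R_1\subset R$ such that all points of $\mathcal Y$ map $R_1$ into $H_1$, and*
$$a\dim H_1+b\operatorname{rank}(R/R_1)\le afn+\rho bn.$$

PROOF. Let $B$ be the smallest algebraic subgroup containing $\mathcal Y$, and $\Xi\subset\operatorname{Lie}B$ the Zariski closure of $\log\mathcal Y$. Ax's theorem ([Ax], [Ki]) gives $\dim\Xi+\dim Y\ge\dim B+\dim\mathcal Y$. So $\Xi$ has codimension at most $f-1$.

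We first show that $\operatorname{Lie}B$ is spanned by elements of rank at most $n$. Consider
$$\Lambda_B\otimes\mathbb C=\operatorname{Lie}B\oplus\overline{\operatorname{Lie}B}\subset\operatorname{Hom}(R,\Lambda_{G'}\otimes\mathbb C).$$
The span of its elements of rank at most $n$ is stable under $\operatorname{Aut}\mathbb C$, and under the complexifications of $i$ and $\pi$. By 3.1.1 it equals $\Lambda_{B'}\otimes\mathbb C$ for a subgroup $B'\subset B$. It contains both components of each point of $\Xi$, so $B'=B$. Projecting to the first summand proves the claim.

Take a smooth point $v\in\Xi$ of maximal rank, and put $R_v=\ker v\subset R\otimes\mathbb C$. By the usual description of the tangent space of a determinantal variety, every element of $T_v\Xi$ maps $R_v$ into the image of $v$. Now $\operatorname{Lie}B$ is spanned by $T_v\Xi$ and at most $f-1$ elements of rank at most $n$. Hence $\operatorname{Lie}B$ maps $R_v$, which has codimension at most $n$, into one space of dimension at most $fn$.

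It remains to make these spaces rational. Put $\mathfrak b=\operatorname{Lie}B$ if $\rho=1$, and $\mathfrak b=\Lambda_B\otimes\mathbb C$ if $\rho=2$. In both cases $\mathfrak b$ is a space of linear maps defined over $\mathbb Q$. For subspaces $R'\subset R\otimes\mathbb C$, let $\mathfrak b(R')$ be the span of all images, and set
$$\psi(R')=\frac a\rho\dim\mathfrak b(R')+b\operatorname{codim}R'.$$
At $R_v$ for $\rho=1$, and at $R_v\cap\overline{R_v}$ for $\rho=2$, we have $\psi\le afn+\rho bn$. Since $\psi$ is submodular, a sum of minimizers is a minimizer. The largest minimizer is therefore stable under $\operatorname{Aut}\mathbb C$, and so equals $R_1\otimes\mathbb C$ for some $R_1\subset R$. Let $H_1$ be the sum of the images of $B$ under evaluation at the elements of $R_1$. Then $\dim\mathfrak b(R_1\otimes\mathbb C)=\rho\dim H_1$, and the lemma follows. ∎

To apply this to the single point $\Theta$, we must know on how large a neighbourhood an inclusion of germs remains valid. Shrink $X^\circ$ so that it is smooth, is the complement of a hypersurface in $X$, and has étale coordinates over $k$. Let $\xi=(\xi_1,\dots,\xi_t)$ be these coordinates centred at $z\in X^\circ$.

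The differential of $x\mapsto\log(x-z)$ consists of invariant forms. So the Taylor coefficients of this map in $\xi$ are regular functions of $z$ over $k$. For $z$ near $\Theta$, this series and those of all regular functions converge on a polydisc of fixed radius, each with bounds uniform in $z$. For a linear map $L$ from $\operatorname{Lie}G^\ell$ to the $d\times\ell$ matrices, let $I_{z,L}\subset\mathbb C_v[[\xi]]$ be generated by the minors of order $n+1$ of $L\log(x-z)$.

**3.3 Lemma.** *There are a constant $c$ and a finite set $\mathcal Q$ of regular functions of $(z,L)$ over $k$ with the following property. For every $z$ near $\Theta$ and every $L$, there is $q\in\mathcal Q$ with $q(z,L)\ne0$ such that, if the minors vanish at $x$ and*
$$|\xi(x)|\le\left(\frac{\min(1,|q(z,L)|)}{2+|L|}\right)^c,$$
*then every regular function on $X^\circ$ whose expansion lies in $I_{z,L}$ vanishes at $x$.*

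PROOF. We use Hironaka's division with parameters, as in [BM]. By Noetherian induction, it suffices to treat a set $\{q\ne0\}$ that is dense in a given closed $k$-irreducible subvariety of the parameter space. Let $A$ be the coordinate ring of this subvariety, and $I$ the ideal generated by the minors in $\operatorname{Frac}(A)[[\xi]]$.

Order the monomials by weights $w_1,\dots,w_t\in[1,2]$ that are linearly independent over $\mathbb Q$. The set $\mathcal N$ of lowest exponents of nonzero elements of $I$ is a finite union of sets $\alpha_i+\mathbb N^t$. After truncating and clearing denominators, we find $A[\xi]$-linear combinations of the minors of the form
$$g_i=q\xi^{\alpha_i}+\text{higher terms},\qquad0\ne q\in A.$$
If $I=0$, take $q=1$.

Define a continuous linear operator $\mathsf D$ on $A[1/q][[\xi]]$ as follows. It fixes $\xi^\beta$ for $\beta\notin\mathcal N$. For $\beta\in\mathcal N$ it sends $\xi^\beta$ to $\xi^\beta-\xi^{\beta-\alpha_i}g_i/q$, where $i$ is the least index with $\beta\in\alpha_i+\mathbb N^t$. The limit $\mathsf D^\infty$ of its powers exists, and its values have no exponent in $\mathcal N$. As it preserves membership in $I$, it kills every monomial multiple of a minor. Its specialization at a point with $q\ne0$ therefore kills $I_{z,L}$.

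At such a point use the norm $\sum|u_\beta|r^{\langle w,\beta\rangle}$ on series $\sum u_\beta\xi^\beta$. The coefficient of $\xi^\beta$ in $g_i$ is at most $(2+|L|)^cc^{|\beta|}$, and the higher terms exceed $\xi^{\alpha_i}$ in weight by a fixed amount. Let $r$ be a sufficiently large fixed power of $\min(1,|q|)/(2+|L|)$. Then $\mathsf D$ at least halves the norm of any series supported in $\mathcal N$.

Hence for $u\in I_{z,L}$ of finite norm, $\mathsf D^\nu u$ converges in norm, and its limit is $\mathsf D^\infty u=0$. If $|\xi(x)|\le r^2$ and the minors vanish at $x$, then $(\mathsf D^\nu u)(x)=u(x)$ for all $\nu$. So $u(x)=0$. ∎

**3.4 Proposition.** *Let $\Delta$ be large and $Z$ as in Proposition 2.1. Let $Z\subset J(H,R)$, where $\deg H\le\Delta^d$ and $R$ is generated by vectors of length at most $\Delta$. Then*
$$\varphi_0\le\varphi(H,R)+n\,f(H,R).$$

PROOF. Put $f=f(H,R)$ and $G'=G/H$. Note that $Z$ meets $X^\circ$, and that $G^\ell/J(H,R)$ embeds in $\operatorname{Hom}(R,G')$. If $f=0$, then $X\subset J(H,R)$ and we are done. So let $f\ge1$. Then $Z\ne X$, and $\epsilon=\operatorname{dist}Z$ satisfies $0<\epsilon\le e^{-\Delta}$.

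*Case 1: $f\ge2$, or $K$ is $p$-adic.* Choose $z\in Z(\mathbb C_v)$ within $2\epsilon$ of $\Theta$, and put $u=\log(\Theta-z)$. Then $|u|\ll\epsilon$, and $\exp(s\cdot(y-u))\in H$ for all $s\in R$. Let
$$R'=\{s\in R: s\cdot(y-u)\in\operatorname{Lie}H\}.$$
In the $p$-adic case $R'=R$.

In the complex case we claim that $\operatorname{rank}(R/R')\le\rho n$. Let $\omega$ be the exterior product of a basis from 3.1.2: that of $\Lambda_H$ over $\mathbb R$ if $\rho=2$, and that of $\Omega_H$ over $\mathbb C$ if $\rho=1$. The map $s\mapsto(s\cdot(y-u))\wedge\omega$ has kernel $R'$ and takes values in a fixed lattice. If its rank exceeded $\rho n$, there would be $\rho n+1$ of the given generators $s_i$ for which
$$\bigwedge_i\big(s_i\cdot(y-u)\big)\wedge\omega$$
is a nonzero vector of a fixed lattice. But $\bigwedge_i(s_i\cdot y)=0$, so this vector has length at most $\Delta^c\epsilon$, which is impossible for large $\Delta$.

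In both cases, by Cramer's rule, we may replace $R'$ by a subgroup of finite index with a basis of length at most $\Delta^c$. By 3.1.2 there is a $k$-linear endomorphism $P$ of $\operatorname{Lie}G$ with kernel $\operatorname{Lie}H$ and entries of height $\ll\log\Delta$. Let $Lv$ be the matrix whose columns are the $P(s\cdot v)$, for $s$ in the basis of $R'$, completed by zeros. The entries of $L$ have height $\ll\log\Delta$. Since $Lu=Ly$ has rank at most $n$, the generators of $I_{z,L}$ vanish at $\Theta$.

Take $q$ from Lemma 3.3. Homogenizing $q(\cdot,L)$ gives a form of size $\ll\log\Delta$ that does not vanish on $Z$. For each fixed $\nu$, Proposition 2.1 applies to its $\nu$-th power and gives $|q(\Theta,L)|\ge\Delta^{-c}\epsilon^{1/\nu}$. Also $|q(z,L)-q(\Theta,L)|\le\Delta^c\epsilon$. Taking $\nu$ large, we see that $x=\Theta$ satisfies the hypotheses of Lemma 3.3.

Now suppose that $\varphi_0>\varphi(H,R)+nf$. The ideal $I_{z,L}$ is defined algebraically, so for this paragraph we may identify $\mathbb C_v$ with $\mathbb C$ as a field. Let $Y$ be the closure of the image of $X$ in $\operatorname{Hom}(R',G')$; it has dimension at most $f$. The zero germ of $I_{z,L}$ maps into the germ of $Y$ at $0$ on which the logarithm has rank at most $n$. Apply Lemma 3.2 to each component of the latter, using the pair $(H,R')$ if it is a point. The zero germ is then covered by finitely many groups $J(H_1,R_1)$ with
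$$\varphi(H_1,R_1)\le\varphi(H,R')+afn+\rho bn\le\varphi(H,R)+nf<\varphi_0.$$
In the complex case the middle inequality uses $af+2\rho b\le f$, which holds because $f\ge2$. None of these groups contains $X$, so some nonzero $g\in k[X^\circ]$ vanishes on all of them. By Rückert's Nullstellensatz, a power of $g$ lies in $I_{z,L}$.

Lemma 3.3 now gives $g(\Theta)=0$. This contradicts the definition of $X$.

*Case 2: $f=1$ and $K=\mathbb C$.* By 2.2.2, the image $\beta$ of $\Theta$ is a generic point of a one-dimensional connected subgroup $B\subset\operatorname{Hom}(R,G')$. Each $s\in R$ defines a homomorphism $p_s:B\to G'$. The group $H'=\sum p_s(B)$ is isogenous to a power of $B$.

Let $n_1$ be the dimension of the image of $V$ in $\operatorname{Lie}(G'/H')$. For $s\in R$, the images there of the $s\cdot y$ are periods, so they form a group of rank at most $\rho n_1$. Let $R'$ consist of the $s\in R$ with image zero. For $s\in R'$, the classes of the $s\cdot y$ in $\operatorname{Lie}G'$ lie in $\operatorname{Lie}H'$, and they span a space of dimension at most $n_2=n-n_1$.

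Put $F=\operatorname{End}(B)\otimes\mathbb Q$. Let $\lambda_0$ be a logarithm of $\beta$, and $\lambda_1,\dots,\lambda_e$ an $F$-basis of the rational span of the periods of $B$. These $e+1$ numbers are independent over $F$, because $\beta$ is not torsion. In the coordinates given by the isogeny, $s\mapsto s\cdot y$ on $R'$ has a matrix $\sum\lambda_iP_i$, where the $P_i$ have entries in $F$ and $P_0$ represents $s\mapsto p_s$. The conjugates of $(\lambda_i)$ under $\operatorname{Aut}(\mathbb C/F)$ span $\mathbb C^{e+1}$. So $P_0$ is a combination of $e+1$ matrices of rank at most $n_2$.

We obtain a pair whose group contains $X$ in either of two ways: enlarge $H$ by $\sum_{s\in R'}p_s(B)$, or shrink $R'$ to $\{s:p_s=0\}$. Therefore
$$\varphi_0\le\varphi(H,R)+\rho bn_1+(e+1)\min\big(a,[F:\mathbb Q]\,b\big)\,n_2.$$
The coefficient of $n_2$ is $\min(2a,2b)\le a+b$ for $B=\mathbb G_m$. For an elliptic curve, which requires $\rho=2$, it is $\min(2a,4b)$ or $\min(3a,3b)$, and both are at most $a+2b$. Thus $\varphi_0\le\varphi(H,R)+n$. ∎

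## 4 Proof of the main theorems

PROOF OF THEOREM I. Suppose the assertion fails. Only finitely many dimensions and ranks occur, so it still fails after $a$ and $b$ are slightly decreased. We may therefore assume that $a+\rho b<1$ and $\varphi_0\ge(t+1+2\eta)n$ for some $\eta>0$. Fix $N>t/\eta$.

For large $\Delta$, take $Z$ from Proposition 2.1 and the pairs $(H_j,R_j)$ from Proposition 2.3. By Proposition 3.4,
$$\bar\varphi\ge\varphi_0-n\bar f\ge n(t+1-\bar f+2\eta).$$
Since $\bar f\le t$, we may take $U=\Delta^{t+1-\bar f+\eta}$ in 2.3.1. For the resulting form $Q$ and the variety $W$ of 2.3.2, Proposition 2.1 gives
$$\Delta^{t+1-\bar f+\eta}\le-\log\|Q\|<M\sigma(W)\ll\Delta^{t+1-\bar f+t/N}.$$
This is false for large $\Delta$. ∎

PROOF OF THEOREM II. 1. Put $\mu=m\ell/(\rho m+\ell)$. Apply Theorem I to $G=E^m$ and $y_j=\kappa_j\theta$, with $n=1$, $a=\mu/m$ and $b=\mu/\ell$. Let $r$ be the codimension of $H$, and $r'$ the rank of $R=\{s:s\cdot\Theta\in H\}$. Then
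$$t+1\ge2\mu-ar-br'.$$
The right side is at least $\mu$ if $r=0$ or $r'=0$.

Otherwise, $\operatorname{Lie}H$ is defined by an $r$-dimensional space of $F$-linear forms $\lambda$. For $\lambda\ne0$ and $0\ne s\in R$, the product $\lambda(\theta)(s\cdot\kappa)$ is a nonzero rational multiple of a period. This is impossible in the $p$-adic case. In the complex case it forces $r,r'\le\rho$, so $t+1\ge2\mu-\rho$. This suffices when $\mu\ge\rho$, and for $\mu\le1$ there is nothing to prove.

There remains the complex elliptic case with $1<\mu<2$. Here the claim is only that one of the points is transcendental when $m\ell>2m+\ell$. This is Ramachandra's theorem ([Ra]; [Wa1], ch. 4).

2. The only possibilities are $H=0$ and $H=G$. Take $a=\ell/(2d+\ell)$ and $b=d/(2d+\ell)$. ∎

## A Proof of Proposition 2.3

We use the following properties of the embedding ([Wa1], Appendix II).

- Addition is given by a finite complete system of bihomogeneous laws.
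- Multiplication by an integer $q$ is given locally by forms of degree $\ll q^\rho$.
- Over $\mathbb C$, the map $\exp$ has entire coordinates $\vartheta_i$ with $\big|\log\max_i|\vartheta_i(v)|\big|\ll1+|v|^\rho$.

Fix $\rho'>\rho$ with $a+\rho'b<1$. Expand $s$ in a large fixed base $q$, and apply Horner's scheme. Each step multiplies degrees by $O(q^\rho)$, with a constant independent of $q$. So near any given point, $x\mapsto s\cdot x$ is given by a tuple $\Phi_s$ of forms over $k$ whose degree and affine height are $\ll(1+|s|)^{\rho'}$.

For $Y\subset G(\mathbb C_v)$, let $\mathcal H(Y;D)$ be the Hilbert function of the projective closure of $Y$.

**A.1 Lemma.**

1. *$\mathcal H(Y;2D)\ll\mathcal H(Y;D)$, and $\mathcal H(g+Y;D)\ll\mathcal H(Y;D)$ for $g\in G$.*
2. *If $Y$ is closed of pure dimension $e$, then $\mathcal H(Y;D)\ll\deg Y\cdot D^e$. The reverse inequality holds if $Y$ is a union of components of the zero set in $G$ of forms of degree $\ll D$.*

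PROOF. 1. Dehomogenize by a linear form that vanishes on no component. The standard monomials for a graded order are closed under division. The map $\alpha\mapsto\lfloor\alpha/2\rfloor$ on their exponents has bounded fibres, which gives the first inequality. A translation is given at the generic points of all components by one tuple of forms of bounded degree, which gives the second.

2. The upper bound is in [Ch]. The lower bound holds in degree $cD$ by [CP], and hence in degree $D$ by part 1. ∎

In particular, translation changes degrees by a bounded factor. For a connected subgroup $H$, let $\delta(H)$ be the least $\delta\ge1$ such that $H$ is a component of the zero set in $G$ of forms of degree at most $\delta$. By Bézout's theorem, $\deg H\ll\delta(H)^d$.

Let $\zeta\in G^\ell(\mathbb C_v)$ be a generic point of $Z$ over $k$. Put $\Sigma(S)=\{s\cdot\zeta:|s|\le S\}$, and let $\nu_H(S)$ be the number of cosets of $H$ that meet $\Sigma(S)$. The stabilizer argument of [Ph2] gives the following bound for the rank of the evaluation map.

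**A.2 Lemma.** *For all positive integers $D,S$ there is a connected algebraic subgroup $H$ with $\delta(H)\ll D$ and*
$$\mathcal H(\Sigma((d+1)S);D)\gg\nu_H(S)\deg H\cdot D^{\dim H}.$$

PROOF. Let $c$ bound the degrees of the addition laws. For $0\le i\le d+1$, let $E_i$ be the zero set in $G$ of the forms of degree $c^{d+1-i}D$ that vanish on $\Sigma(iS)$. Then $E_i+\Sigma(S)\subset E_{i+1}$, so $\dim E_i=\dim E_{i+1}$ for some $i\le d$.

Let $Y$ be a component of $E_i$ of maximal dimension, and $H$ the identity component of its stabilizer. The set $\{g:g+Y\subset E_{i+1}\}$ contains $\Sigma(S)$, is a finite union of cosets of $H$, and is defined by forms of degree $\ll D$. So $\delta(H)\ll D$, and the lower bound of A.1.2 applies to $\Sigma(S)+H$. A translate of this set lies in $E_{i+1}$. In degree $c^{d-i}D$, the Hilbert functions of $E_{i+1}$ and $\Sigma((i+1)S)$ agree. Now use A.1.1. ∎

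**A.3 Lemma.** *Let $Y\subset G$ be an irreducible variety over $\bar{\mathbb Q}$ that meets the connected subgroup $H$ but is not contained in it. Then some form over $\bar{\mathbb Q}$ of size $\ll\delta(H)$ vanishes on $H$ but not on $Y$.*

PROOF. Put $\delta=\delta(H)$. The closure $Y'$ of $Y+H$ is irreducible and strictly contains $H$. So some form $P$ of degree $\delta$ vanishes on $H$ but not on $Y'$. After dehomogenizing, the products of $1,P,\dots,P^{q-1}$ with polynomials that are independent on $H$ are independent on $Y'$. Hence, by A.1.1, for a large constant $q$,
$$\mathcal H(Y';2q\delta)\ge q\,\mathcal H(H;q\delta)\ge2r,\qquad\text{where }r=\mathcal H(H;2q\delta).$$

Take $2r$ monomials of degree $2q\delta$ that are independent on $Y'$. Their combinations that vanish on $H$ form a space defined over $k$, of dimension at least $r$. Torsion points are dense in $H$ and have bounded height, so this space is cut out by evaluation at $r$ of them and has height $\ll r\delta$. By Siegel's lemma [BV], it contains a nonzero form of height $\ll\delta$. This form does not vanish on $Y+g$ for some torsion point $g\in H$. Compose it with translation by $g$. ∎

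*Choice of the pairs.* For $0\le j\le N$ put
$$D_j=\lceil\Delta^{aj/N}\rceil,\qquad S_j=\lceil\Delta^{bj/N}\rceil,\qquad r_j=\mathcal H(\Sigma((d+1)S_j);D_j).$$
For $j\ge1$, let $H_j$ be given by Lemma A.2 for $(D_j,S_j)$. Let $R_j$ be generated by the $s$ with $|s|\le2S_j$ and $s\cdot\zeta\in H_j$. Then $Z\subset J_j:=J(H_j,R_j)$, and the stated bounds for $H_j$ and $R_j$ hold.

Using a largest Plücker coordinate of $R_j$, choose a complementary coordinate subspace whose vectors $u$ have distance $\gg|u|$ from $R_j\otimes\mathbb R$. Translate the box $|s|\le(d+1)S_{j-1}$ by the points $|u|\le S_j/2$ of a grid of mesh $cS_{j-1}$ in this subspace. For large $c$, different translates give disjoint sets of cosets of $H_j$. Therefore
$$\nu_{H_j}(S_j)\gg(S_j/S_{j-1})^{\ell-\operatorname{rank}R_j}\,\nu_{H_j}((d+1)S_{j-1}).$$
On the other hand, A.1.2 gives
$$r_{j-1}\ll\nu_{H_j}((d+1)S_{j-1})\deg H_j\cdot D_{j-1}^{\dim H_j}.$$
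With Lemma A.2 we get $r_j\gg r_{j-1}\Delta^{\varphi(H_j,R_j)/N}$. Hence $r_N\gg\Delta^{\bar\varphi}$.

*Part 1.* We use the method of redundant variables ([LN], ch. 14). Fix an integer $w>(d+\ell)/\eta$. Since $U\le\Delta^{d+\ell}$, we have $U^{nw+1}=o(r_N^w)$.

Choose $r_N$ monomials of degree $D_N$ that are independent on $\Sigma=\Sigma((d+1)S_N)$. Their $r_N^w$ products in $w$ sets of variables are independent on $\Sigma^w$. Composed with $\vartheta$, they become analytic functions on $V^w$.

Scale the coordinates on $V$ so that the unit polydisc contains all $s\cdot y$ with $|s|\le(d+1)S_N$. The Taylor coefficients of order $\nu$ of these functions are then at most $e^{c\Delta}2^{-\nu}$. In the $p$-adic case this is arranged by first replacing $y$ with a fixed multiple $p^ey$, which does not affect Theorem I, and by using affine coordinates at the origin for $\vartheta$.

As $K$ is locally compact, we can apply the box principle to the $O(U^{nw})$ coefficients of order $O(U)$, each to precision $e^{-O(U)}$. For any prescribed constant $C$, it gives a nonzero combination $P$ of the products, with coefficients $0,\pm1$, whose function is at most $e^{-CU}$ on the unit polydisc.

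Choose $(s_1\cdot\zeta,\dots,s_w\cdot\zeta)\in\Sigma^w$ at which $P\ne0$, and formulas $\Phi_{s_i}$ valid at $\zeta$. The form $Q=P(\Phi_{s_1},\dots,\Phi_{s_w})$ does not vanish at $\zeta$. Its degree and affine height are $\ll D_NS_N^{\rho'}=o(\Delta)$, so $|Q|\ge e^{-\Delta}$. The vector $\Phi_{s_i}(\Theta)$ is a scalar multiple of $\vartheta(s_i\cdot y)$, with scalar at most $\exp(cS_N^{\rho'})$. Hence $\log\|Q\|\le-CU+O(\Delta)\le-U$ for large $C$.

*Part 2.* Put $g_j=f(J_1\cap\dots\cap J_j)\ge f(J_j)$ and $g=g_N$. Let $W\supset Z$ be the closure of a $k$-component of $X^\circ\cap J_1\cap\dots\cap J_N$. By 2.2.1, it has dimension $t-g$. For $1\le i\le g$, let $j(i)$ be the least $j$ with $g_j\ge i$.

Starting from $\mathcal C_0=\{X\}$, we construct finite sets $\mathcal C_i$ of irreducible varieties over $\bar{\mathbb Q}$ of dimension $t-i$. The members of $\mathcal C_i$ cover $W$, and each contains a geometric component of $W$.

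By 2.2.1, a member $Y$ of $\mathcal C_{i-1}$ is not contained in $J_1\cap\dots\cap J_{j(i)}$. So $s\cdot Y\not\subset H_j$ for some $j\le j(i)$ and some $s\in R_j$ with $|s|\le2S_j$. Lemma A.3, applied to the closure of $s\cdot Y$ and composed with a suitable $\Phi_s$, gives a form of size $\ll\Delta^{j(i)/N}$ that vanishes on $W$ but not on $Y$. Cut each $Y$ with its form, and keep the components that contain a component of $W$. This defines $\mathcal C_i$.

By the arithmetic Bézout inequality with absolute heights, this step multiplies the sum of degrees and heights by $O(\Delta^{j(i)/N})$. The members of $\mathcal C_g$ are the geometric components of $W$. Hence
$$\sigma(W)\ll\Delta^{\,t-g+1+\sum_i j(i)/N}=\Delta^{\,t+1-\sum_i(N-j(i))/N}.$$
Finally, $\sum_i(N-j(i))=\sum_jg_j-g\ge N\bar f-t$. ∎
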